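\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}
\allowdisplaybreaks

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\NN}{\mathcal N}
\newcommand{\II}{\mathcal I}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\kk}{\mathsf k}
\newcommand{\dd}{\mathsf d}
\newcommand{\je}{\langle\eta\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Loc}{\mathrm{Loc}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
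\numberwithin{equation}{section}

\begin{document}

\title[Large gap probabilities without radial symmetry]{Large gap probabilities of spherical and random normal\\ matrix ensembles without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the probability that a smooth Jordan domain of arbitrary shape contains none of the $n$ eigenvalues of the complex induced spherical ensemble, or of a random normal matrix with a general potential. For domains in the bulk, we prove that its logarithm has a complete expansion
$$
c_1n^2+c_2n\log n+c_3n+c_4\sqrt n+c_5\log n+c_6+c_7n^{-1/2}+c_8n^{-1}+\cdots,
$$
and we express $c_1,\dots,c_6$ through the balayage measure and the conformal geometry of the domain. Neither the domain nor the potential is assumed to have any symmetry. Earlier results gave the first six terms in radially symmetric situations, and the first term otherwise.
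\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Spherical and random normal matrix ensembles}

A weight $\omega=\omega_n\ge0$ on $\C$ defines the determinantal Coulomb gas
\begin{equation}\label{gas}
\frac1{Z_n}\prod_{1\le j<k\le n}|z_j-z_k|^2\prod_{j=1}^n\omega(z_j)\,dA(z_j),\qquad dA(z)=\frac{d^2z}\pi .
\end{equation}
We deal with two families of weights; see \cite{BF25} for background. The first is
\begin{equation}\label{sph}
\omega(z)=\frac{|z|^{2c}}{(1+|z|^2)^{N+1}},\qquad N=n+\alpha+c,\qquad \alpha,c>-1 .
\end{equation}
This is the complex induced spherical ensemble. Stereographic projection turns it into a gas on the sphere with charges $c$ and $\alpha$ at the poles $0$ and $\infty$. For $\alpha=c=0$ it describes the eigenvalues of a quotient of two independent Ginibre matrices \cite{Kr09}. To \eqref{sph} we attach the potential $Q(z)=\log(1+|z|^2)$.

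The second family is the random normal matrix model
\begin{equation}\label{rnm}
\omega=e^{-nQ},\qquad Q:\C\to\R\cup\{+\infty\}\ \text{lower semicontinuous},\qquad \liminf_{z\to\infty}\frac{Q(z)}{\log|z|^2}>1,
\end{equation}
which contains the Ginibre ensemble $Q(z)=|z|^2$. In both cases the particles fill a set called the droplet, which for \eqref{sph} is the whole plane. On open subsets of the droplet where $Q$ is smooth, their limiting distribution is
$$
d\sigma=\rho\,dA,\qquad \rho=\Delta Q,\qquad \Delta=\partial\bar\partial .
$$

\subsection{Main results: large gap probabilities}

Let $U\subset\C$ be a bounded Jordan domain with $C^\infty$ boundary, and put
$$
\PP_n(U):=\mathbb P\big[\,z_j\notin U\text{ for }j=1,\dots,n\,\big].
$$
For the weight \eqref{sph}, integers $\alpha,c\ge0$ and a centred disc $U$, Byun and Park \cite[Theorem 1.1]{BP24} found $\log\PP_n(U)$ up to an error $\OO(n^{-1/12})$. We remove the symmetry of the hole, allow real charges, and continue the expansion to all orders.

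The coefficients are best written in the metric $ds=\sqrt\rho\,|dz|$. Its Gaussian curvature is $4K$, where
$$
K=-\frac{\Delta\log\rho}{2\rho}.
$$
Thus $K=1$ for the spherical ensemble and $K=0$ for the Ginibre ensemble. Let $\kappa$ be the geodesic curvature of $\partial U$ and $\partial_y$ the outward unit normal derivative in this metric. We abbreviate
$$
\oint f:=\frac1{2\pi}\int_{\partial U}f\,ds,\qquad\text{so that}\qquad \oint\kappa=1-2\int_UK\,d\sigma
$$
by the Gauss--Bonnet theorem. We write $f^U$ for the harmonic extension of $f|_{\partial U}$ to $U$, and $\NN f=\partial_yf^U$ for the Dirichlet-to-Neumann operator. Let $g_U(z,\zeta)=-\log|z-\zeta|+\OO(1)$ be the Green function of $U$, and set
$$
\mathcal E(f)=\iint_{U\times U}g_U(z,\zeta)f(z)f(\zeta)\,d\sigma(z)\,d\sigma(\zeta),\qquad p_0=\tfrac12\partial_y(Q-Q^U),\qquad q_0=\log p_0 .
$$
Here $p_0>0$ by Hopf's lemma. It is the density of the balayage of $\sigma|_U$, that is, $\oint p_0f=\int_Uf^Ud\sigma$. For a conformal map $\varphi$ of the unit disc $\D$ onto $U$, define the Liouville action
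\begin{equation}\label{Liouville}
L(U)=\frac1{2\pi}\int_\D|\nabla\lambda|^2\,d^2\zeta+\frac1\pi\int_0^{2\pi}\lambda(e^{i\vartheta})\,d\vartheta,\qquad \lambda=\log\big(|\varphi'|\sqrt{\rho\circ\varphi}\,\big).
\end{equation}
It does not depend on the choice of $\varphi$ (take $v=0$ in Lemma~\ref{Lem_var}). We also need two constants from \cite{BP24},
\begin{align*}
\II_1&=\sqrt2\int_{-\infty}^0\log\big(\tfrac12\erfc t\big)\,dt+\sqrt2\int_0^\infty\log\big(\sqrt\pi\,te^{t^2}\erfc t\big)\,dt,\\
\II_2&=\int_\R\Big[\frac{(1+t^2)e^{-t^2}}{\sqrt\pi\erfc t}-\Big(t^3+\frac32t\Big)\mathbf 1_{t>0}\Big]dt .
\end{align*}
Finally, with $\zeta'(-1)$ the derivative of the Riemann zeta function, let
\begin{equation}\label{shape}
\mathfrak C(U)=\frac{L(U)}{12}+\frac14\oint q_0\NN q_0+\frac12\oint\kappa q_0+\oint\frac1{p_0}-\frac23\,\II_2\oint\kappa+\frac{\log(2\pi)}4-\zeta'(-1).
\end{equation}
The sign $\sim$ denotes a complete expansion: every truncation has an error of the order of the first omitted power.

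\begin{thm}[\textbf{Large gap probabilities of the spherical ensemble}]\label{Thm_sph}
Consider the weight \eqref{sph} with fixed real $\alpha,c>-1$. Let $U$ be a bounded smooth Jordan domain containing $0$, and normalise $\varphi(0)=0$. Then, as $N=n+\alpha+c\to\infty$,
$$
\log\PP_n(U)\sim A_1N^2+A_2N\log N+A_3N+A_4\sqrt N+A_5\log N+A_6+\sum_{j\ge1}A_{6+j}N^{-j/2},
$$
where the $A_j$ do not depend on $n$, and
\begin{align*}
A_1&=-\mathcal E(1),\qquad A_2=-\frac{\sigma(U)}2,\qquad A_3=\Big(1-\frac{\log(2\pi)}2\Big)\sigma(U)-\oint p_0q_0+c\,Q^U(0),\\
A_4&=\II_1\oint1,\qquad A_5=\frac13-\frac{\sigma(U)}2+\frac{c-c^2}2,\\
A_6&=\mathfrak C(U)+\Big(\frac14-\frac{\log(2\pi)}2\Big)\sigma(U)+c\,q_0^U(0)-c^2\log|\varphi'(0)|+\log G(c+1).
\end{align*}
Here $G$ is the Barnes function.
\end{thm}

Only the local structure of the weight matters for such an expansion, and this leads to our second result.

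\begin{thm}[\textbf{Large gap probabilities for a general potential}]\label{Thm_gen}
Consider the weight \eqref{rnm}. Let $U$ be a smooth Jordan domain whose closure lies in the interior of the droplet, and assume that $Q$ is $C^\infty$ with $\Delta Q>0$ near $\overline U$. Then, as $n\to\infty$,
$$
\log\PP_n(U)\sim C_1n^2+C_2n\log n+C_3n+C_4\sqrt n+C_5\log n+C_6+\sum_{j\ge1}C_{6+j}n^{-j/2},
$$
where the $C_j$ do not depend on $n$, and
\begin{align*}
C_1&=-\mathcal E(1),\qquad C_2=-\frac{\sigma(U)}2,\\
C_3&=\Big(1-\frac{\log(2\pi)}2\Big)\sigma(U)+\frac12\int_U\log\rho\,d\sigma-\oint p_0\log(p_0\sqrt\rho\,),\\
C_4&=\II_1\oint1,\qquad C_5=\frac13,\qquad C_6=\mathfrak C(U)-\mathcal E(K)+\int_U\Big(q_0^U-\frac14\Big)K\,d\sigma .
\end{align*}
\end{thm}

\begin{rem}[Meaning of the coefficients]
The formulas for $C_2$ and $C_4$ prove the conjecture of \cite[Remark 1.2]{BP24} for smooth strictly subharmonic potentials, without the radial symmetry assumed there. The coefficient $C_3$ contains the entropies of $\sigma|_U$ and of its balayage. By the Polyakov--Alvarez formula \cite{OPS88}, $L(U)/12$ equals $-\frac12\log\det$ of the Dirichlet Laplacian of $(U,ds)$, up to an absolute constant and a multiple of $\oint\kappa$. The term $\frac14\oint q_0\NN q_0$ is of strong Szeg\H o type and vanishes in every radial case.
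\end{rem}

\begin{rem}[Elliptic holes]
For the Ginibre ensemble and an ellipse $z(t)=a\cos t+ib\sin t$ with $a,b<1$, one has $p_0=2ab|z'(t)|/(a^2+b^2)$. Hence
$$
C_1=-\frac{a^3b^3}{2(a^2+b^2)},\qquad C_2=-\frac{ab}2,\qquad C_3=ab\Big(1-\log\frac{\sqrt{2\pi}\,ab(a+b)}{a^2+b^2}-\frac{(a-b)^2}{2(a^2+b^2)}\Big).
$$
\end{rem}

\subsection{Related works and further results}

\subsubsection{Radially symmetric gaps}
When both the weight and the hole are radial, $\PP_n(U)$ is a product of $n$ one-dimensional integrals. From this product, Forrester \cite{Fo92} obtained four terms for the Ginibre ensemble. Charlier \cite{Ch24} was the first to reach the constant term, for the Mittag-Leffler ensemble, and \cite{BP24} did the same on the sphere. General radial potentials were then treated by Allard, Forrester, Lahiry and Shen \cite{AFLS25}, Shen and Forrester \cite{SF26}, and Noda \cite{No26}. The last paper gives six terms for a centred disc, including $C_5=\frac13$, with error $\OO(n^{-1/12}\log^3n)$, and it allows a real charge at the origin. Some of these works also cover annular holes, unbounded holes or symplectic ensembles, none of which we consider.

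\subsubsection{Gaps of general shape}
Without symmetry the product formula is lost. The leading coefficient was identified by potential theory in \cite{AR17,Ad18,Ch23}. To our knowledge, none of the later coefficients was known for a general hole; see also the review in \cite[Section 1.1]{No26}. The closest work on the correlation kernel is that of Cronvall and Wennman \cite{CW25}, who found its scaling limit at a general analytic hard wall. On the diagonal, their limit corresponds to the first term $p^2$ of Proposition~\ref{Prop_wall}. The constant $C_6$ requires this density to relative precision $o(n^{-2})$.

\subsubsection{Free energies and conformal geometry}
Zabrodin and Wiegmann \cite{ZW06} predicted that determinants of Laplacians enter the free energy of a gas with a soft edge. Johansson and Viklund \cite{JV23} found the Loewner energy in the free energy of a gas confined to a Jordan domain without external potential; for gases on a curve, see \cite{JW26} and its references. In \cite{JV23,JW26} the equilibrium measure lives on a curve. In our problem its singular part touches a two-dimensional part, and the transition between the two produces the half-integer powers of $n$.

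\subsubsection{Several holes}
Separated holes turn out to be independent to all orders.

\begin{cor}[\textbf{Independence of separated holes}]\label{Cor_several}
Let $U_1,\dots,U_J$ satisfy the assumptions of Theorem~\ref{Thm_gen} and have disjoint closures. Then for some $\delta>0$,
$$
\log\PP_n(U_1\cup\dots\cup U_J)=\sum_{i=1}^J\log\PP_n(U_i)+\OO(e^{-\delta\sqrt n}).
$$
In particular, the coefficient of $\log n$ is $J/3$.
\end{cor}

\subsection*{Organisation of the paper}
Section~\ref{Sec_outline} explains the method and collects the tools. In Section~\ref{Sec_wall} we expand the particle density on the boundary of the hole. Section~\ref{Sec_sph} integrates this expansion and proves Theorem~\ref{Thm_sph}. Theorem~\ref{Thm_gen} and Corollary~\ref{Cor_several} are proved in Section~\ref{Sec_gen}. The appendix treats spherical caps, which supply the constant of integration.

\section{Outline of proofs}\label{Sec_outline}

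The argument has four steps.

\begin{itemize}
\item We deform the hole. The derivative of $\log\PP_n(U)$ is an integral of the density on $\partial U$ of the gas conditioned to avoid $U$ (Lemma~\ref{Lem_Had}). Integrating a differential identity is a standard method for one-dimensional gaps, see e.g.\ \cite{DIK08}, and shape variations are used formally in \cite{ZW06}.
\smallskip
\item We expand this density to all orders (Proposition~\ref{Prop_wall}). The Bergman kernel of the exterior of $U$, restricted to $\partial U$, is modelled by a pseudodifferential operator $B$. It is a relative of the magnetic Dirichlet-to-Neumann operator \cite{HKN25}, and we construct its symbol recursively, as is classical for such operators \cite{LU89}. Polynomials also extend into $U$, which forces their boundary values into a Hardy space. We impose this constraint by a Wiener--Hopf factorisation, as in operator proofs of the strong Szeg\H o theorem \cite{Wi76}.
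\smallskip
\item We recognise the expansion as the shape derivative of an explicit functional, up to five absolute constants. These, and the constant of integration, are read off from spherical caps. This is where \cite{BP24} is used.
\smallskip
\item We show that the gap probability depends only on the weight near $\overline U$ (Lemma~\ref{Lem_local}), by weighted $\bar\partial$-estimates of the kind used in \cite{AHM10}. A general potential can therefore be glued to the spherical one, and the hole moved into the spherical region.
\end{itemize}

We first introduce a class of weights that contains both models. Fix $c>-1$ and let $N-n$ be a real constant. For an open set $O$, put $O^*=O$ if $c=0$ and $O^*=O\setminus\{0\}$ otherwise. We call $\omega=\omega_n$ \emph{admissible on $O$} if, for large $n$, the function $(1+|z|^2)^{n-1}\omega$ is integrable and the following hold.
\begin{itemize}
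\item[(A1)] On $O$ we have $\omega=|z|^{2c}e^{-NQ-W}\sqrt\rho$, with fixed $Q,W\in C^\infty(O)$ and $\rho=\Delta Q>0$.
\item[(A2)] There are subharmonic functions $\phi_n\le n\log(1+|z|^2)+\mathrm{const}(n)$ on $\C$ such that $(1+|z|^2)\omega\le Ce^{-\phi_n}$ a.e., and such that $\phi_n-nQ$ is smooth and independent of $n$ on $O^*$.
\end{itemize}
We write
$$
w=\Delta W/\rho,\qquad m=N+w,\qquad h=(2N)^{-1/2}.
$$
The weight \eqref{sph} is admissible on $\C$ with $W=0$. Indeed, take $\phi_n=(n+\alpha_0+c_0)\log(1+|z|^2)-c_0\log|z|^2$, where $\alpha_0=\min(\alpha,0)$ and $c_0=\min(c,0)$.

The weight of Theorem~\ref{Thm_gen} is admissible near $\overline U$ with $c=0$, $N=n$ and $W=\frac12\log\rho$, so that $w=-K$. Here $\phi_n=n\check Q$, where $\check Q$ is the integral of $\log|z-\cdot|^2$ against the equilibrium measure plus a constant. By Frostman's conditions \cite[Theorem I.1.3]{ST97}, the constant can be chosen so that $\check Q\le Q$ a.e., with equality near $\overline U$.

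A \emph{hole} is a bounded smooth Jordan domain with $\overline U\subset O$. If $c\ne0$ we require $0\in U$ and $\varphi(0)=0$. A \emph{deformation} is a family of holes $U_\tau=\varphi_\tau(\D)$, with $\tau$ in a compact interval and $\varphi_\tau(\zeta)$ jointly smooth up to $|\zeta|=1$. We denote by $v$ the outward normal velocity of $\partial U_\tau$ in the metric $ds$.

Let $\Omega=\C\setminus U$ and $\|f\|_\Omega^2=\frac1{2\pi}\int_\Omega|f|^2\omega\,d^2z$, and define $\|f\|_\C$ in the same way. Let $H$ be the space of polynomials of degree less than $n$ with the norm $\|\cdot\|_\Omega$. For an orthonormal basis $(\mathsf P_j)$ of $H$, the \emph{wall density} is
\begin{equation}\label{def_k}
\kk(z)=\frac{\omega(z)}{\rho(z)}\sum_j|\mathsf P_j(z)|^2=\frac{\omega(z)}{\rho(z)}\max_{0\ne f\in H}\frac{|f(z)|^2}{\|f\|_\Omega^2},\qquad z\in\partial U .
\end{equation}

\begin{lem}[\textbf{Differential identity}]\label{Lem_Had}
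Along a deformation, $\frac d{d\tau}\log\PP_n(U_\tau)=-\oint v\,\kk$.
\end{lem}

\begin{proof}
By Andr\'eief's identity, $\PP_n(U)$ is a constant times $\det\big(\int_\Omega z^j\bar z^k\omega\,d^2z\big)_{j,k=0}^{n-1}$. Apply Jacobi's formula, noting that the boundary sweeps Euclidean area at the rate $v\,ds/\rho$.
\end{proof}

Put $\Phi=NQ+W-c\log|z|^2$ and $p=\frac12\partial_y(\Phi-\Phi^U)$. By Green's formula,
\begin{equation}\label{balayage}
\oint pf=\int_Uf^Um\,d\sigma-cf^U(0).
\end{equation}
Thus $p=Np_0+p_1$ with $p_1$ independent of $N$, and $p>0$ for large $N$. Let the arclength $s$ run clockwise along $\partial U$, and define the increasing function $\theta(s)$ by $\varphi^{-1}=e^{-i\theta}$ on $\partial U$. With subscripts denoting derivatives, set
$$
q=\log p,\qquad \varepsilon=\frac N{p^2}-\frac\kappa{2p},\qquad S=\frac{\theta_{sss}}{\theta_s}-\frac32\Big(\frac{\theta_{ss}}{\theta_s}\Big)^2+\frac{\theta_s^2}2 .
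$$
The symbol $\Loc$ stands for a linear combination of
\begin{equation}\label{loc}
N,\qquad \sqrt N\kappa,\qquad \kappa^2,\qquad K,\qquad w
\end{equation}
whose coefficients are absolute real constants. They may change from one formula to the next.

\begin{prop}[\textbf{Asymptotic behaviour of the wall density}]\label{Prop_wall}
For an admissible weight and a hole $U$, the function $\kk-(m+K)\log N$ has a complete expansion in integer powers of $h$ in $L^1(\partial U)$. Along a deformation the expansion is uniform and its coefficients are continuous in $\tau$. Moreover,
\begin{align}
\begin{split}\label{wall}
\kk&=p^2-\kappa p+(m+K)(2q-\log N)+\frac{2N^2}{p^2}-\frac{3N\kappa}p-\frac S6\\
&\quad-p\NN q-p\varepsilon\NN q-p\NN\varepsilon-\frac{q_s^2-(\NN q)^2}4+\frac{q_{ss}}2+\frac p2\NN\Big(\frac{\NN q}p\Big)+\Loc+\OO(h).
\end{split}
\end{align}
\end{prop}

Two standard tools enter the proof. The first is H\"ormander's estimate \cite[Section 4.4]{Ho90}. If $\phi$ is subharmonic on $\C$, and smooth with $\Delta\phi>0$ near the compact support of a bounded function $u$, then $\bar\partial r=u$ has a solution with $\int|r|^2e^{-\phi}\le2\int|u|^2e^{-\phi}/\Delta\phi$. We use it in the following form.

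\begin{lem}[\textbf{Correction to a polynomial}]\label{Lem_dbar}
Let $\omega$ be admissible on $O$ and let $\mathcal C\subset O^*$ be compact. Let $\psi=\delta\sqrt N\chi$, where $0\le\delta\le1$ and $\chi$ is a fixed smooth real function whose gradient is supported in $\mathcal C$. For large $n$ and bounded $u$ supported in $\mathcal C$, there is $r$ with
$$
\bar\partial r=u,\qquad r=\OO(|z|^{n-1})\ \text{at }\infty,\qquad \|e^{-\psi}r\|_\C\le CN^{-1/2}\|e^{-\psi}u\|_\C .
$$
Given $z_0$ in a fixed compact set disjoint from $\mathcal C$, one can also require $r(z_0)=0$. The constant $C$ does not depend on $n,\delta,u,z_0$.
\end{lem}

\begin{proof}
The function $\phi_n+2\psi$ is subharmonic. On $\mathcal C$ its Laplacian is comparable to $N$, and $e^{-\phi_n}$ is comparable to $\omega$. H\"ormander's solution is holomorphic near $\infty$, so it is $\OO(|z|^{n-2})$ by the growth of $\phi_n$. The norm bound follows from (A2). To obtain $r(z_0)=0$, solve with the datum $u/(z-z_0)$ and multiply by $z-z_0$. The factor $1+|z|^2$ in (A2) absorbs this multiplication.
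\end{proof}

The second tool describes a pseudodifferential operator acting on an oscillating function. Put $D_s=-i\partial_s$ and $\je=1+|\eta|$. Let $S^\nu$ be the class of symbols, periodic in $s$, with $\partial_s^j\partial_\xi^l\mathsf a=\OO(\langle\xi\rangle^{\nu-l})$, and let $\Op(\mathsf a)e^{i\xi s}=\mathsf a(s,\xi)e^{i\xi s}$.

\begin{lem}[cf.\ Section 18 in \cite{Sh01}]\label{Lem_WKB}
Let $\mathsf a\in S^\nu$. Let $f$ and $\psi'$ be bounded with all derivatives, where $\psi$ is real and $\inf|\psi'|>0$. Then for $\Lambda\ge1$ and every $l_0$,
$$
e^{-i\Lambda\psi}\Op(\mathsf a)(fe^{i\Lambda\psi})=\sum_{l<l_0}\frac{\partial_\xi^l\mathsf a(s,\Lambda\psi')}{l!}\,D_r^l\Big[f(s+r)e^{i\Lambda(\psi(s+r)-\psi(s)-r\psi'(s))}\Big]_{r=0}+\OO(\Lambda^{\nu-l_0/2}),
$$
together with all $s$-derivatives. The implied constant is at most a seminorm of $\mathsf a$ times a constant depending on the bounds for $f$ and $\psi'$. The factor $D_r^l[\cdots]_{r=0}$ is a polynomial in $\Lambda$ of degree at most $l/2$.
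\end{lem}

Finally, let $\mathcal A^\nu$ be the class of smooth functions of $(s,\eta)$ that decay rapidly with all derivatives as $\eta\to-\infty$, and that have a termwise differentiable expansion in $\eta^\nu,\eta^{\nu-1},\dots$ as $\eta\to+\infty$.

\section{The density at the hard wall}\label{Sec_wall}

In this section we prove Proposition~\ref{Prop_wall}. Each estimate involves finitely many derivatives of the data, and is therefore uniform along a deformation.

\subsection{Boundary coordinates}

On a thin collar $0\le y\le y_0$ outside $U$, let $z(s,y)$ be the point at distance $y$ on the geodesic normal to $\partial U$ at $s$. The metric is $J^2ds^2+dy^2$, where
$$
J=1+\kappa y-2Ky^2+\OO(y^3),\qquad z_y=iz_s/J .
$$
Choose a real function $\gamma$ with $\gamma_y=-\Phi_s/(2J)$, and $\gamma_s=\Phi_y/2$ at $y=0$. We identify a function $f$ on the collar with
\begin{equation}\label{gauge}
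u=f\,z_s^{1/2}e^{-\Phi/2+i\gamma}.
\end{equation}
Then $|u|^2ds\,dy=|f|^2\omega\,d^2z$. After one turn around $\partial U$, the function $u$ is multiplied by a unimodular constant that does not depend on $f$. Our operators act on functions with this multiplier, and $\langle g,g'\rangle=\oint g\overline{g'}$.

We have $f_y+J^{-1}D_sf=2\bar z_y\bar\partial f$. Under \eqref{gauge} this expression becomes $(\partial_y+\DD)u$, where
\begin{equation}\label{Dirac}
\DD=J^{-1/2}(D_s+A)J^{-1/2},\qquad A=\tfrac12J\Phi_y-\gamma_s=2\int_0^ymJ\,dy .
\end{equation}
The last equality holds because $A=0$ at $y=0$ and $2A_y=(J\Phi_y)_y+(\Phi_s/J)_s=4J\Delta\Phi/\rho$. Note that $\DD$ is symmetric for each $y$.

Let $\widetilde\Phi$ be a harmonic conjugate of $\Phi^U$, and $\Theta=\gamma+\widetilde\Phi/2$ on $\partial U$. The Cauchy--Riemann equations give $\Theta_s=p$. The functions
$$
e_k=\theta_s^{1/2}e^{i\Theta+ik\theta},\qquad k\in\mathbb Z+\tfrac12,
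$$
form an orthonormal basis. Let $\Pi$ be the projection onto the span of those with $k<0$, and $\Pi^\perp=1-\Pi$. With $\zeta=\varphi^{-1}$, the holomorphic function $\zeta^j(\zeta')^{1/2}e^{(\Phi^U+i\widetilde\Phi)/2}$ corresponds on $\partial U$ to a unimodular multiple of $e_{-j-1/2}$. Hence \emph{the smooth elements of $\operatorname{ran}\Pi$ are exactly the boundary values of functions holomorphic in $U$ and smooth on $\overline U$.}

\subsection{The boundary operator}

We construct an approximate solution of $(\partial_y+\DD)(-\partial_y+\DD)x=0$ with prescribed boundary values. Put $y=ht$ and $\xi=\eta/h$. On functions $e^{i\xi s}x(s,\eta,t)$, the operator $h\DD$ acts as
$$
\dd=J^{-1}(\eta+hD_s+hA)+\frac{ihJ_s}{2J^2}\sim\sum_{i\ge0}h^i\dd_i .
$$
Taylor's formula gives $\dd_0=\eta+t$ and
\begin{align*}
\dd_1&=D_s-\kappa(\eta t+\tfrac12t^2),\\
\dd_2&=(\kappa^2+2K)\eta t^2+(\tfrac12\kappa^2+\tfrac43K)t^3+2wt-\kappa tD_s+\tfrac i2\kappa_st .
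\end{align*}
For every $i\ge1$, the operator $\dd_i$ is a combination of $\eta t^i$, $t^{i+1}$, $t^{i-1}$ and $t^{i-1}D_s$, with coefficients smooth in $s$.

We solve $(\partial_t+\dd)u=0$, $(-\partial_t+\dd)x=u$, $x|_{t=0}=1$ by formal series $u=\sum h^ju_j$ and $x=\sum h^jx_j$. With $\psi=\eta t+t^2/2$, define recursively
\begin{equation}\label{recursion}
u_j=e^{-\psi}\Big(b_j-\int_0^te^\psi\sum_{i=1}^j\dd_iu_{j-i}\Big),\qquad x_j=e^\psi\int_t^\infty e^{-\psi}\Big(u_j-\sum_{i=1}^j\dd_ix_{j-i}\Big),
\end{equation}
where $b_j(s,\eta)$ is fixed by $x_j|_{t=0}=\delta_{j0}$. This is possible because $b_j$ enters $x_j|_{t=0}$ with the coefficient $1/\beta$, where
$$
\beta(\eta)=\Big(\int_0^\infty e^{-2\psi}dt\Big)^{-1}=\frac{2e^{-\eta^2}}{\sqrt\pi\erfc\eta}\in\mathcal A^1 .
$$

\begin{lem}[\textbf{The symbols}]\label{Lem_symbol}
We have $b_j\in\mathcal A^{1-j}$. For all $l,l',\nu\ge0$, uniformly in $\eta\in\R$ and $t\ge0$,
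\begin{equation}\label{xbound}
\partial_s^l\partial_t^{l'}x_j=\OO\big(\je^{l'-j}(1+\je t)^{-\nu}\big).
\end{equation}
The function $b_1$ is a multiple of $\kappa$, and $b_2$ is a combination of $\kappa^2$, $K$, $w$ and $i\kappa_s$. In both cases the coefficients are universal real functions of $\eta$. As $\eta\to+\infty$,
\begin{equation}\label{b012}
b_0=2\eta+\frac1\eta-\frac1{\eta^3}+\OO(\eta^{-5}),\quad b_1=-\kappa+\frac{3\kappa}{2\eta^2}+\OO(\eta^{-4}),\quad \re b_2=\frac{2(K+w)}\eta+\OO(\eta^{-3}).
\end{equation}
\end{lem}

\begin{proof}
We have $b_0=\beta$, $u_0=\beta e^{-\psi}$ and $x_0=e^\psi\erfc(\eta+t)/\erfc\eta$. Let $\mathfrak R$ be the ring of polynomials in $t,\eta,\beta$ with coefficients smooth in $s$. Polynomial combinations of $e^{-(\eta+t)^2}$ and $\erfc(\eta+t)$ are preserved by $\int_t^\infty$. Induction therefore gives
\begin{equation}\label{ring}
b_j\in\beta\mathfrak R,\qquad u_j\in\mathfrak Ru_0,\qquad x_j\in\mathfrak Ru_0+\mathfrak Rx_0 .
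\end{equation}
In particular, $b_j\in\mathcal A^\nu$ for some integer $\nu$.

Let $\eta\ge0$. Say that a function has order $\nu$ if it and each of its $s$-derivatives is $\OO(\je^\nu(1+\je t)^Ce^{-\psi})$ for some $C$. The operator $\dd_i$ adds $1-i$ to the order. Each of the operations $e^{-\psi}\int_0^te^\psi$ and $e^\psi\int_t^\infty e^{-\psi}$ lowers it by one. For the second, use $\psi(t+t')-\psi(t)\ge\psi(t')\ge\je t'-\frac12$. By induction, $b_j=\OO(\je^{1-j})$, $u_j$ has order $1-j$, and $x_j$ has order $-j$.

Let $\eta\le0$. Then $u_0=\OO(e^{-\eta^2/2-(\eta+t)^2/2})$. The same bound holds for $x_0$ when $t\ge|\eta|$, while $x_0\le2e^{-|\eta|t/2}$ when $t\le|\eta|$. By \eqref{ring}, $u_j$ decays rapidly in $(\eta,t)$, and so does $x_j$ in the region $t\ge1$. For $t\le1$ we use
$$
x_j=e^\psi\Big(\delta_{j0}-\int_0^te^{-\psi}\Big(u_j-\sum_{i=1}^j\dd_ix_{j-i}\Big)\Big),
$$
which gives $\partial_s^lx_j=\OO(\je^{-j}(1+\je t)^Ce^\psi)$ by induction. This proves \eqref{xbound} for $l'=0$. The $t$-derivatives are estimated from the differential equations.

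The functions $u_0,x_0$ do not depend on $s$. Hence $u_1,x_1$ are real multiples of $\kappa$, and $b_2$ has the stated form. The terms of $\dd_1,\dd_2$ containing $D_s$ or $\kappa_s$ affect neither $b_1$ nor $\re b_2$. Without them the system is a scalar differential equation, for which $\sum h^jb_j=1/\int_0^\infty\exp(-2\int_0^t\dd)\,dt$ as formal series. Let $\mathbb E$ be the mean for the probability measure $\beta e^{-2\psi}dt$ on $(0,\infty)$. We obtain
$$
b_1=\beta\,\mathbb EV_1,\qquad \re b_2=\beta\big(\mathbb EV_2-\tfrac12\mathbb E[V_1^2]+(\mathbb EV_1)^2\big),
$$
where $V_1=-\kappa(\eta t^2+\frac13t^3)$ and $V_2=\frac23(\kappa^2+2K)\eta t^3+(\frac14\kappa^2+\frac23K)t^4+2wt^2$. Watson's lemma gives the expansion of $\beta$ in \eqref{b012}, as well as
$$
\mathbb E\,t^l=\frac{l!}{(2\eta)^l}\Big(1-\frac{l(l+3)}{4\eta^2}+\OO(\eta^{-4})\Big).
$$
Substitution yields the other two formulas.
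\end{proof}

Fix a large integer $M$ and a cutoff $\chi(y)$ equal to $1$ near $y=0$ and to $0$ near $y=y_0$. For smooth $g=\sum_\xi\hat g(\xi)e^{i\xi s}$, define
$$
Xg=\chi(y)\sum_\xi\hat g(\xi)e^{i\xi s}\sum_{j<M}h^jx_j(s,h\xi,y/h),\qquad Fg=(-\partial_y+\DD)Xg,\qquad Bg=Fg|_{y=0}.
$$
At $t=0$ we have $x_j=\delta_{j0}$ and $\dd=\eta+hD_s$. Therefore $Xg|_{y=0}=g$ and
$$
B=\Op(b),\qquad b(s,\xi)=\sum_{j<M}h^{j-1}b_j(s,h\xi).
$$
The symbol $b$ lies in $S^1$ with seminorms $\OO(\sqrt N)$, and hence so does the symbol of $B^*$. Let $T:H\to L^2(\partial U)$ be the restriction to $y=0$ under \eqref{gauge}. Elements of $H$ are annihilated by $\partial_y+\DD$, so integration by parts gives the exact identity
\begin{equation}\label{reproduce}
\langle P,Fg\rangle_\Omega=\langle TP,g\rangle,\qquad P\in H .
\end{equation}

We call a quantity \emph{negligible} if it is $\OO((N+|k|)^{-\nu})$, where $\nu\to\infty$ as $M\to\infty$. If no index $k$ is present, we put $k=0$. Fix $\epsilon_0>0$ so small that the frequency $p+k\theta_s$ of $e_k$ is comparable to $N+|k|$ for $k\ge-\epsilon_0N$, and to $-|k|$ for $k\le-N/\epsilon_0$. In these two ranges Lemma~\ref{Lem_WKB} applies to $e_k$ with $\Lambda=N+|k|$.

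\begin{lem}\label{Lem_negl}
The function $(\partial_y+\DD)Fe_k$ is uniformly negligible for all $k$. So is $Be_k$ for $k\le-N/\epsilon_0$.
\end{lem}

\begin{proof}
In $(\partial_t+\dd)(-\partial_t+\dd)\sum_{j<M}h^jx_j$, the powers $h^l$ with $l<M$ cancel by \eqref{recursion}. By \eqref{xbound}, the other terms are $\OO(h^M\je^{2-M})$. This includes the Taylor remainders of $\dd$, which obey the same bounds as $h^M\dd_M$. It also includes the terms with derivatives of $\chi$, where $t$ is comparable to $1/h$. Hence
$$
\sup|(\partial_y+\DD)Fg|\le C\sum_\xi|\hat g(\xi)|\,(\sqrt N+|\xi|)^{2-M}.
$$
For $g=e_k$ this is $\OO(N^{(3-M)/2})$. If $|k|\ge N/\epsilon_0$, non-stationary phase gives $\hat e_k(\xi)=\OO(|k|^{-\infty})$ when $|\xi/k|$ is small, and the sum is $\OO(|k|^{3-M})$. The second claim follows from Lemma~\ref{Lem_WKB}, because the $b_j$ decay rapidly at $-\infty$ and $h|k|\ge(|k|/(2\epsilon_0))^{1/2}$.
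\end{proof}

\subsection{The Wiener--Hopf correction}

In this subsection we conjugate all operators by $e^{i\Theta}$ and keep their names. Then $e_k=\theta_s^{1/2}e^{ik\theta}$ and $\Pi$ do not depend on $N$. An operator is \emph{smoothing} if its matrix entries in this basis are $\OO((|j|+|k|)^{-\infty})$. Bounds for smoothing operators refer to all the corresponding seminorms. The \emph{diagonal} of such an operator $Y$ is $\sum_k(Ye_k)\overline{e_k}$, the value at $(s,s)$ of its kernel with respect to $ds/2\pi$. It is not affected by the conjugation.

Summing a geometric series, we find that for small $r\ne0$ the kernel of $\Pi$ is
\begin{equation}\label{Szego}
\Pi(s+r,s)=\frac{\sqrt{\theta_s(s+r)\theta_s(s)}}{2i\sin\frac12(\theta(s+r)-\theta(s))}=\frac1{ir}\Big(1+\frac S{12}r^2+\OO(r^3)\Big).
\end{equation}

\begin{lem}[\textbf{Asymptotic behaviour of $\Sigma_1$}]\label{Lem_WH}
There is a smoothing operator $Y=\Pi^\perp Y\Pi=\OO(1)$ such that $\Pi^\perp B(\Pi+Y)=\OO(h^{M-2})$ and $BY=\OO(N)$ as smoothing operators. The diagonal $\Sigma_1$ of $BY$ has a complete expansion in powers of $h$, and
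$$
\re\Sigma_1=-p\NN q-p\varepsilon\NN q-p\NN\varepsilon-\frac{q_s^2-(\NN q)^2}4+\frac{q_{ss}}2+\frac p2\NN\Big(\frac{\NN q}p\Big)+\OO(h).
$$
\end{lem}

\begin{proof}
\emph{Step 1: expansion of $B$.} For $|k|\le\epsilon_0N$, Lemmas~\ref{Lem_WKB} and \ref{Lem_symbol} expand $(Be_k)/e_k$ in the powers $h^{-2},h^{-1},\dots$, with coefficients smooth in $(s,k/N)$. Expand these coefficients by Taylor's formula in $k/N=2h^2k$. This produces differential operators $B_l$, independent of $N$, such that $B^{\rm err}=B-\sum_{l<l_0}h^{l-2}B_l$ satisfies
$$
\langle B^{\rm err}e_k,e_j\rangle=\OO\big(h^{l_0-2}|k|^{l_0}\langle j-k\rangle^{-\infty}\big),\qquad |k|\le\epsilon_0N .
$$
Now let $|k|>\epsilon_0N$. Each $C^l$-norm of $B^{\rm err}e_k$ is bounded by a power of $|k|$. For $j>0$, Lemma~\ref{Lem_WKB} applied to $B^*e_j$ gives $\langle B^{\rm err}e_k,e_j\rangle=\OO((j+|k|)^C\langle j-k\rangle^{-\infty})$. In this range any power of $h$ can be gained at the cost of a power of $|k|$. Since $|j-k|=|j|+|k|$ for $k<0<j$, we conclude that
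\begin{equation}\label{Berr}
B^{\rm err}=\OO(h^{l_0-2})\ \text{on }C^\infty,\qquad \Pi^\perp B^{\rm err}\Pi=\OO(h^{l_0-2})\ \text{as a smoothing operator}.
\end{equation}
For $\xi$ comparable to $N$, \eqref{b012} shows that $b-2\xi=2N/\xi-\kappa+\OO(1/N)$, and that the $l$-th $\xi$-derivative of $b-2\xi$ is $\OO(N^{-l})$. Thus, in both senses of \eqref{Berr},
$$
B=a+2D_s+\OO(h),\qquad a=2p+\frac{2N}p-\kappa=2p(1+\varepsilon).
$$
In particular, $B_0$ is multiplication by $p_0$.

\emph{Step 2: construction of $Y$.} Write $\log p_0=f_0+\bar f_0$ with $f_0$ holomorphic in $U$. Then $e^{\pm f_0}$ preserve $\operatorname{ran}\Pi$, and $e^{\pm\bar f_0}$ preserve $\operatorname{ran}\Pi^\perp$. Hence $\Pi^\perp B_0$ is invertible on the smooth elements of $\operatorname{ran}\Pi^\perp$, with inverse $e^{-\bar f_0}\Pi^\perp e^{-f_0}$. Each $\Pi^\perp B_l\Pi$ is smoothing. The equations
$$
\Pi^\perp B_0Y_l=-\Pi^\perp B_l\Pi-\sum_{i=1}^l\Pi^\perp B_iY_{l-i}
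$$
therefore determine smoothing operators $Y_l=\Pi^\perp Y_l\Pi$ uniquely. By \eqref{Berr}, $Y=\sum_{l<M}h^lY_l$ has the required bounds, and $BY$ has a complete expansion.

\emph{Step 3: the first terms.} Write $\mu=\log a=f+\bar f$ with $f$ holomorphic in $U$, so that $f_s=\frac12(\mu_s-i\NN\mu)$. Then
$$
a+2D_s=e^f(1+Z)e^{\bar f},\qquad Z=2a^{-1/2}D_sa^{-1/2}-\frac{\NN\mu}a=\OO(1/N).
$$
Put $Y^\flat=e^{-\bar f}\Pi e^{\bar f}-\Pi$ and $Y'=Y^\flat-e^{-\bar f}\Pi^\perp Z\Pi e^{\bar f}$. Then $Y'=\Pi^\perp Y'\Pi$ is smoothing and has an expansion in powers of $h$. Furthermore,
$$
(a+2D_s)(\Pi+Y')=e^f\big(\Pi+\Pi Z\Pi-Z\Pi^\perp Z\Pi\big)e^{\bar f},
$$
so $\Pi^\perp B(\Pi+Y')=\OO(h)$. The uniqueness in Step 2 gives $Y=Y'+\OO(h^3)$. Hence
\begin{equation}\label{BY}
BY=(a+2D_s)Y^\flat-e^f\Pi^\perp Z\Pi e^{\bar f}+\OO(h).
\end{equation}
By \eqref{Szego}, $Y^\flat(s+r,s)=i\bar f_s-\frac{ir}2(\bar f_s^2-\bar f_{ss})+\OO(r^2)$. The first operator in \eqref{BY} thus has the diagonal $ia\bar f_s-\bar f_s^2+\bar f_{ss}$.

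For the second, observe that exactly $l$ pairs $k<0<j$ satisfy $j-k=l$, and that $j+k$ sums to zero over these pairs. The matrix entries of $a^{-1/2}D_sa^{-1/2}$ equal $j+k$ times a function of $j-k$, so this part of $Z$ contributes nothing. For multiplication by a real function $\phi=\sum\phi_le^{il\theta}$, the diagonal of $\Pi^\perp\phi\Pi$ is $\theta_s\sum_{l>0}l\phi_le^{il\theta}$, whose real part is $\frac12\NN\phi$. Altogether,
$$
\re\Sigma_1=-\frac a2\NN\mu-\frac{\mu_s^2-(\NN\mu)^2}4+\frac{\mu_{ss}}2+\frac a2\NN\Big(\frac{\NN\mu}a\Big)+\OO(h).
$$
It remains to insert $\mu=\log2+q+\varepsilon+\OO(N^{-2})$, where $\varepsilon=\OO(1/N)$.
\end{proof}

\subsection{The main sum}

We now undo the conjugation by $e^{i\Theta}$ and consider
$$
\Sigma_2=\sum_{k<0}(Be_k)\overline{e_k}.
$$
The series converges absolutely by Lemma~\ref{Lem_negl}.

\begin{lem}[\textbf{Asymptotic behaviour of $\Sigma_2$}]\label{Lem_sea}
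The function $\re\Sigma_2-(m+K)\log N$ has a complete expansion in powers of $h$, uniformly in $s$, and
$$
\re\Sigma_2=p^2-\kappa p+(m+K)(2q-\log N)+\frac{2N^2}{p^2}-\frac{3N\kappa}p-\frac S6+\Loc+\OO(h).
$$
\end{lem}

\begin{proof}
Fix $s$ and a cutoff $\chi_0(r)$ of small support, equal to $1$ near $r=0$. The Fourier transform of $b_j$ in $\eta$ is a Schwartz function away from the origin. Hence, on the support of $1-\chi_0$, the kernel of $B$ on the line is $\OO(h^\infty\langle r\rangle^{-\infty})$ at $(s,s+r)$, with all derivatives. Two integrations by parts against $e^{ik\theta}$ show that this part of the kernel contributes $\OO(h^\infty)$ to $\Sigma_2$.

Let $\pi_s(r)=\chi_0(r)\sum_{k<0}e_k(s+r)\overline{e_k(s)}$, a compactly supported distribution. For fixed $N$, the sum of the moduli of the Fourier transforms of its terms is polynomially bounded. By non-stationary phase, this sum decays rapidly as $\xi\to+\infty$. On the other hand, $b$ and
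$$
\mathcal B(s,\xi)=\int_{-\infty}^\xi b(s,\xi')\,d\xi'=\sum_{j<M}h^{j-2}\int_{-\infty}^{h\xi}b_j(s,\eta)\,d\eta
$$
decay rapidly as $\xi\to-\infty$. We may therefore sum under the integral and integrate by parts:
$$
\Sigma_2+\OO(h^\infty)=\frac1{2\pi}\int b(s,\xi)\,\widehat{\pi_s}(\xi)\,d\xi=\frac1{2\pi}\int\mathcal B(s,\xi)\,\widehat{ir\pi_s}(\xi)\,d\xi .
$$
The singularity of $\pi_s$ is a multiple of $(r-i0)^{-1}$, so $ir\pi_s$ is smooth. By \eqref{Szego},
$$
ir\pi_s(r)=\chi_0(r)\,e^{i(\Theta(s+r)-\Theta(s))}\Big(1+\frac S{12}r^2+\OO(r^3)\Big),
$$
with an amplitude independent of $N$. Since $\mathcal B\in S^2$ has seminorms $\OO(N)$, Lemma~\ref{Lem_WKB} applies.

The term $l=0$ is $\mathcal B(s,p)$, and the term $l=1$ vanishes. The term $l=2$ is $-\frac12\partial_\xi b(s,p)\,(ip_s+S/6)$. Here $\partial_\xi b=2+\OO(h^2)$ and $\im\partial_\xi b=\OO(h^4)$, so its real part is $-S/6+\OO(h^2)$. For $l\ge3$ we have $\partial_\xi^l\mathcal B(s,p)=\OO(h^{2l-2})$, and the $l$-th term is $\OO(h^{l-2})$.

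Since $b_j\in\mathcal A^{1-j}$ and $hp=p_0/(2h)+hp_1$, all these terms have complete expansions in $h$, apart from logarithms in $\mathcal B(s,p)$. The logarithms come from the terms $\eta^{-1}$ of the $b_j$, which are absent for $j\ge3$. Integrating \eqref{b012} and using $h^{-2}=2N$, we get
$$
\re\mathcal B(s,p)=p^2-\kappa p+2(N+w+K)\log(hp)+\frac{2N^2}{p^2}-\frac{3N\kappa}p+\Loc+\OO(h).
$$
The constants of integration for $j=0,1,2$ form a term $\Loc$ by Lemma~\ref{Lem_symbol}. Finally, $2\log(hp)=2q-\log N-\log2$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_wall}}

We show that $\kk-\Sigma_1-\Sigma_2$ is negligible in $L^1(\partial U)$. As $\kk$ is real and $M$ is arbitrary, the proposition then follows from Lemmas~\ref{Lem_WH} and \ref{Lem_sea}.

For $k<0$ put $g_k=e_k+Ye_k$. Since $\operatorname{ran}T\subset\operatorname{ran}\Pi$, we have $T^*g_k=T^*e_k$ and
\begin{equation}\label{twosums}
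\kk=\sum_{k<0}(TT^*e_k)\overline{e_k},\qquad \Sigma_1+\Sigma_2=\sum_{k<0}(Bg_k)\overline{e_k}.
\end{equation}
By Lemma~\ref{Lem_WH}, $\Pi^\perp Bg_k$ is negligible in $C^1$. Let $f_k$ correspond under \eqref{gauge} to
$$
Fg_k-\chi(y)\Pi^\perp Bg_k .
$$
Its boundary value $\Pi Bg_k$ lies in $\operatorname{ran}\Pi$, so $f_k$ extends holomorphically to $U$. Extended by zero beyond the collar, it is a Lipschitz function on $\C$. By Lemma~\ref{Lem_negl}, $\sqrt\omega\,\bar\partial f_k$ is uniformly negligible. Lemma~\ref{Lem_dbar} with $\delta=0$ now gives $P_k\in H$ such that $r_k=f_k-P_k$ has negligible norm $\|r_k\|_\C$.

Let $D$ be a disc of radius $1/N$ centred at $z\in\partial U$. On $D$ the weight varies by a bounded factor, and the Cauchy--Pompeiu formula gives
$$
|r_k(z)|\le CN\|r_k\|_{L^2(D)}+CN^{-1}\sup_D|\bar\partial r_k| .
$$
Hence $\|TP_k-Bg_k\|$ is negligible. By \eqref{reproduce}, $T^*e_k=T^*g_k$ is the orthogonal projection of $Fg_k$ onto $H$. Therefore
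$$
\|T^*e_k-P_k\|_\Omega\le\|Fg_k-P_k\|_\Omega
$$
is negligible as well.

We also need a polynomial bound for $T$. From $\|T^*e_k\|^2=\langle e_k,TP_k\rangle+\langle T^*e_k,T^*e_k-P_k\rangle$ we get
$$
\|T^*e_k\|^2\le2\|TP_k\|+\|T^*e_k-P_k\|^2 .
$$
We have $\|Be_k\|=\OO(N^{3/2})$ for $|k|\le N/\epsilon_0$. With Lemmas~\ref{Lem_negl} and \ref{Lem_WH}, this gives $\sum_{k<0}\|Bg_k\|=\OO(N^3)$, and so $\|T\|^2\le\sum_{k<0}\|T^*e_k\|^2=\OO(N^3)$. Consequently
$$
\|TT^*e_k-Bg_k\|\le\|T\|\,\|T^*e_k-P_k\|_\Omega+\|TP_k-Bg_k\|
$$
is negligible. Summation over $k$ in \eqref{twosums} completes the proof. \qed

\section{Gap probabilities of the spherical ensemble}\label{Sec_sph}

\subsection{The free energy functional}

For an admissible weight and a hole $U$, let
$$
E=\mathcal E(m)-2c\int_Ug_U(0,\cdot)\,m\,d\sigma+c^2\log|\varphi'(0)|
$$
be the renormalised Green energy of $m\sigma-c\delta_0$. The last two terms are omitted if $c=0$. Define
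\begin{align}
\begin{split}\label{def_M}
\MM(U)&=-E-\oint p(q-1)+\frac14\oint q\NN q+\frac12\oint\kappa q+\oint\frac Np+\frac{L(U)}{12}\\
&\quad+\frac12\int_U\Big[(m+K)\log\frac N{2\pi}+w+\frac K2\Big]d\sigma+\II_1\sqrt N\oint1-\frac23\II_2\oint\kappa\\
&\quad-\Big(\frac16+\frac{c+c^2}2\Big)\log N+\frac{\log(2\pi)}4-\zeta'(-1)+\log G(c+1).
\end{split}
\end{align}
We call the pair $(\omega,U)$ \emph{regular} if $\log\PP_n(U)-\MM(U)\sim\sum_{j\ge1}a_jh^j$ for some constants $a_j$.

\begin{lem}\label{Lem_expand}
In the setting of Theorem~\ref{Thm_sph} or \ref{Thm_gen}, the conclusion of the theorem holds if and only if $(\omega,U)$ is regular.
\end{lem}

\begin{proof}
Since $q=\log N+q_0+\log(1+p_1/(Np_0))$, the functional $\MM$ is the sum of multiples of $N^2$, $N\log N$, $N$, $\sqrt N$, $\log N$ and a power series in $1/N$. It remains to compare the first six coefficients. We have
$$
\oint p(q-1)=N\sigma(U)(\log N-1)+N\oint p_0q_0+\oint p_1(\log N+q_0)+\OO(1/N),
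$$
and $\oint\kappa q=(1-2\int_UK\,d\sigma)\log N+\oint\kappa q_0+\OO(1/N)$. We also use
$$
2\int_Ug_U(z,\cdot)\Delta f\,dA=f^U(z)-f(z).
$$

For \eqref{sph} we have $K=1$, $w=0$ and $\oint p_1f=-cf^U(0)$, and
$$
E=N^2\mathcal E(1)-cNQ^U(0)+c^2\log|\varphi'(0)| .
$$
For \eqref{rnm} we have $m=n-K$ and $\oint p_1f=-\int_Uf^UK\,d\sigma$, and
$$
E=n^2\mathcal E(1)-\frac n2\Big(\int_U\log\rho\,d\sigma-\oint p_0\log\rho\Big)+\mathcal E(K).
$$
Substitution in \eqref{def_M} gives $A_1,\dots,A_6$ and $C_1,\dots,C_6$, respectively.
\end{proof}

\subsection{Shape derivatives}

For a functional $\mathcal G$ of the hole, we write $\mathcal G'$ for a function on $\partial U$ such that $\frac d{d\tau}\mathcal G(U_\tau)=\oint v\,\mathcal G'$ along every deformation. For example, $(\int_Uf\,d\sigma)'=2f$, $(\oint1)'=\kappa$ and $(\oint\kappa)'=-4K$.

\begin{lem}[\textbf{Shape derivatives}]\label{Lem_var}
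We have $E'=p^2$, $L'=2S+\kappa^2$ and
\begin{align*}
\Big(\oint p(q-1)\Big)'&=2mq-\kappa p-p\NN q,\\
\Big(\oint q\NN q\Big)'&=\Big(\frac{4m}p-2\kappa\Big)\NN q-2p\NN\Big(\frac{\NN q}p\Big)+q_s^2-(\NN q)^2,\\
\Big(\oint\kappa q\Big)'&=-q_{ss}-4Kq+\frac{2m\kappa}p-\kappa^2-p\NN\Big(\frac\kappa p\Big),\\
\Big(\oint\frac Np\Big)'&=\frac{2N\kappa}p-\frac{2Nm}{p^2}+p\NN\Big(\frac N{p^2}\Big).
\end{align*}
\end{lem}

\begin{proof}
Hadamard's formula reads $g_U(z,\zeta)'=\partial_yg_U(z,\cdot)\,\partial_yg_U(\zeta,\cdot)$. It also applies to $\log|\varphi'(0)|$, which is the regular part of $g_U$ at $(0,0)$. As $p=-\int\partial_yg_U(\zeta,\cdot)\,d(m\sigma-c\delta_0)(\zeta)$, we get $E'=p^2$.

Let a dot denote the $\tau$-derivative following the normal motion of the boundary. The standard formulas for curves on a surface are $(ds)^{\textstyle\cdot}=\kappa v\,ds$ and $(\kappa\,ds)^{\textstyle\cdot}=-(v_{ss}+4Kv)\,ds$. Differentiate \eqref{balayage} for a fixed harmonic polynomial $f$. Since $\NN$ is symmetric and such $f$ are dense in $C(\partial U)$, we obtain
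$$
(p\,ds)^{\textstyle\cdot}=\big(2mv-\NN(pv)\big)ds,\qquad \dot q=\Big(\frac{2m}p-\kappa\Big)v-\frac{\NN(pv)}p .
$$
Moreover, $\oint q\NN q=\frac1{2\pi}\int_U|\nabla q^U|^2d^2z$ has the derivative
$$
\oint v\big(q_s^2+(\NN q)^2\big)+2\oint(\dot q-v\NN q)\NN q .
$$
The four displayed identities now follow from the product rule and the symmetry of $\NN$.

For $L$, let $X=\partial_\tau\varphi/\varphi'$, viewed also as a vector field on $\D$. In polar coordinates $\zeta=re^{i\vartheta}$, write $X=\zeta(V+i\widetilde V)$ on the unit circle. Then $V=ve^{-\lambda}$ and $\partial_\tau\lambda=\re X'+X\cdot\nabla\lambda$. Since $X$ is holomorphic, $2\nabla\lambda\cdot\nabla(X\cdot\nabla\lambda)=\operatorname{div}(|\nabla\lambda|^2X)$. On the circle, $\re X'=V+\widetilde V_\vartheta$ and $\partial_r\re X'=\widetilde V_\vartheta-V_{\vartheta\vartheta}$. Green's formula gives
\begin{align*}
\frac{dL}{d\tau}&=\int_0^{2\pi}\Big[V|\nabla\lambda|^2+2\lambda(\widetilde V_\vartheta-V_{\vartheta\vartheta})+2(V+\widetilde V_\vartheta+V\lambda_r+\widetilde V\lambda_\vartheta)\Big]\frac{d\vartheta}{2\pi}\\
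&=\int_0^{2\pi}V\Big[(1+\lambda_r)^2+1+\lambda_\vartheta^2-2\lambda_{\vartheta\vartheta}\Big]\frac{d\vartheta}{2\pi}.
\end{align*}
Finally, $1+\lambda_r=\kappa e^\lambda$, and $\theta_s=e^{-\lambda}$ implies $1+\lambda_\vartheta^2-2\lambda_{\vartheta\vartheta}=2Se^{2\lambda}$.
\end{proof}

\begin{prop}[\textbf{Invariance under deformation}]\label{Prop_deform}
Let $\omega$ be admissible and let $(U_\tau)$ be a deformation. If $(\omega,U_\tau)$ is regular for one value of $\tau$, then it is regular for all.
\end{prop}

\begin{proof}
Insert Lemma~\ref{Lem_var} into \eqref{def_M}, and replace $m$ by $N$ in the terms of order one. This gives
\begin{align*}
-\MM'&=p^2+\big[2mq-\kappa p-p\NN q\big]-\Big[p\varepsilon\NN q-\frac p2\NN\Big(\frac{\NN q}p\Big)+\frac{q_s^2-(\NN q)^2}4\Big]\\
&\quad+\Big[\frac{q_{ss}}2+2Kq-\frac{N\kappa}p+p\NN\Big(\frac\kappa{2p}\Big)\Big]-\Big[\frac{2N\kappa}p-\frac{2N^2}{p^2}+p\NN\Big(\frac N{p^2}\Big)\Big]\\
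&\quad-\frac S6-(m+K)\log N+\Loc+\OO(1/N),
\end{align*}
where the error is a power series in $1/N$. Up to a term $\Loc$, this is the right-hand side of \eqref{wall}. Lemma~\ref{Lem_Had} and Proposition~\ref{Prop_wall} therefore show that, uniformly in $\tau$,
\begin{equation}\label{defect}
\frac d{d\tau}\big(\log\PP_n(U_\tau)-\MM(U_\tau)\big)\sim\oint v\,\Loc+\sum_{j\ge1}a_j(\tau)h^j .
\end{equation}
It suffices to prove that the five absolute constants in this term $\Loc$ vanish.

Take the weight \eqref{sph} with $\alpha=c=0$. For any constant $w\in\R$ it is admissible with $N=n-w$ and $W=wQ$. The quantities $m$ and $p$ do not depend on this choice of $w$. The functional $\MM$ depends on it only by $\OO(1/n)$, because $(n+1)\log(1-w/n)+w=\OO(1/n)$. By Proposition~\ref{Prop_cap} and Lemma~\ref{Lem_expand}, $\log\PP_n-\MM=\OO(h)$ for every disc $\{|z|<R\}$ and every $w$.

Integrate \eqref{defect} between two arbitrary radii. The coefficients of $N$, $\sqrt N$ and $1$ must vanish separately. Hence $\Loc=0$ whenever $K=1$, $\kappa=1/R-R$ and $w\in\R$. The functions \eqref{loc} are linearly independent as functions of $(N,R,w)$, so all five constants are zero.
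\end{proof}

\subsection{Proof of Theorem~\ref{Thm_sph}}

The map $\varphi$ is smooth on $\overline\D$ with non-vanishing derivative. The maps $\varphi_\tau(\zeta)=\varphi(\tau\zeta)/\tau$ for $0<\tau\le1$, together with $\varphi_0(\zeta)=\varphi'(0)\zeta$, deform a centred disc into $U$. The disc is regular by Proposition~\ref{Prop_cap} and Lemma~\ref{Lem_expand}. Hence so is $U$, by Proposition~\ref{Prop_deform}, and Lemma~\ref{Lem_expand} gives the theorem. \qed

\medskip

When $c=0$, translations are also allowed as deformations. Thus, for a weight admissible on all of $\C$ with $c=0$, either every hole is regular or none is. In particular, every hole is regular for the weight $\omega^{\rm sp}=(1+|z|^2)^{-n-1}$.

\section{Gap probabilities for a general potential}\label{Sec_gen}

\subsection{Locality}

\begin{lem}[\textbf{Locality of the gap probability}]\label{Lem_local}
Let $\omega^{(1)},\omega^{(2)}$ be admissible on a neighbourhood $O$ of $\overline U$, with $c=0$ and the same $\rho$. Suppose that $\omega^{(2)}=|F_n|^2\omega^{(1)}$ on $O$, where $F_n$ is holomorphic and has no zeros. Then for some $\delta>0$,
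$$
\log\PP_n^{(2)}(U)=\big(1+\OO(e^{-\delta\sqrt N})\big)\log\PP_n^{(1)}(U).
$$
\end{lem}

\begin{proof}
Let $U_\tau=\varphi(\tau\D)$ for $0<\tau\le1$. Then $v>0$, and $\PP_n^{(i)}(U_\tau)\to1$ as $\tau\to0$. By Lemma~\ref{Lem_Had} and symmetry, it suffices to prove
\begin{equation}\label{compare}
\kk^{(2)}(z_0)\ge(1-Ce^{-\delta\sqrt N})\,\kk^{(1)}(z_0),
\end{equation}
uniformly in $\tau$ and $z_0\in\partial U_\tau$.

Let $\Omega=\C\setminus U_\tau$. We first work with $\omega^{(1)}$. Let $f\in H$ have minimal norm subject to $f(z_0)=1$. It is orthogonal to all elements of $H$ that vanish at $z_0$. Fix a smooth $\chi$ with $0\le\chi\le1$, equal to $0$ near $\overline U$ and to $1$ outside a compact subset of $O$. Put $\psi=\delta\sqrt N\chi$. Lemma~\ref{Lem_dbar} gives $r$ with
$$
\bar\partial r=\bar\partial(e^{2\psi}f),\qquad r(z_0)=0,\qquad \|e^{-\psi}r\|_\C\le C\delta\|e^\psi f\|_\Omega .
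$$
The function $(e^{2\psi}-1)f-r$ belongs to $H$ and vanishes at $z_0$. Pairing it with $f$, we get
$$
\|e^\psi f\|_\Omega^2=\|f\|_\Omega^2+\langle r,f\rangle_\Omega\le\|f\|_\Omega^2+C\delta\|e^\psi f\|_\Omega^2 .
$$
For a small fixed $\delta$, it follows that $\|e^\psi f\|_\Omega\le2\|f\|_\Omega$.

Now take $\chi_1\in C_c^\infty(O)$ with $0\le\chi_1\le1$, equal to $1$ on $\{\chi\ne1\}$. The $\omega^{(2)}$-norm of $\bar\partial(\chi_1f/F_n)$ is at most $Ce^{-\delta\sqrt N}\|f\|_\Omega$. Lemma~\ref{Lem_dbar} for $\omega^{(2)}$ corrects $\chi_1f/F_n$ to a polynomial of degree less than $n$. This polynomial has the value $1/F_n(z_0)$ at $z_0$, and its $\omega^{(2)}$-norm on $\Omega$ is at most $(1+Ce^{-\delta\sqrt N})\|f\|_\Omega$. The extremal property \eqref{def_k} gives \eqref{compare}.
\end{proof}

Suppose that the two weights in Lemma~\ref{Lem_local} also have the same $N$ and $w$ near $\overline U$. Then they have the same $\MM(U)=\OO(N^2)$, so $(\omega^{(1)},U)$ is regular if and only if $(\omega^{(2)},U)$ is.

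\subsection{Proof of Theorem~\ref{Thm_gen}}

Choose a simply connected neighbourhood $O_1$ of $\overline U$. We take it relatively compact in an open subset of the droplet on which $Q$ is smooth and $\rho>0$. Then $\sigma(\overline{O_1})<1$. Hence there is a smooth positive probability density $\widetilde\rho$ with respect to $dA$ that equals $\rho$ on $O_1$ and $(1+|z|^2)^{-2}$ outside a compact set. Choose $\widetilde W\in C_c^\infty(\C)$ equal to $\frac12\log\rho$ on $O_1$, and put
$$
\widetilde Q(z)=\log(1+|z|^2)+\int\log|z-\zeta|^2\Big(\widetilde\rho(\zeta)-\frac1{(1+|\zeta|^2)^2}\Big)dA(\zeta),\qquad \widetilde\omega=e^{-n\widetilde Q-\widetilde W}\sqrt{\widetilde\rho}\,.
$$
The integral is bounded and $\Delta\widetilde Q=\widetilde\rho$. So $\widetilde\omega$ is admissible on $\C$ with $c=0$, $N=n$ and $\phi_n=n\widetilde Q$.

Let $D$ be a disc far from the origin. Near $\overline D$ the function $\widetilde Q-\log(1+|z|^2)$ is harmonic and $\widetilde W=0$, so Lemma~\ref{Lem_local} applies to $\omega^{\rm sp}$ and $\widetilde\omega$. Since $(\omega^{\rm sp},D)$ is regular, so is $(\widetilde\omega,D)$. By the observation at the end of Section~\ref{Sec_sph}, $(\widetilde\omega,U)$ is regular.

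On $O_1$ we have $\widetilde\omega=e^{-n\widetilde Q}$, and $\widetilde Q-Q$ is harmonic. A second application of Lemma~\ref{Lem_local} shows that $(e^{-nQ},U)$ is regular. Lemma~\ref{Lem_expand} completes the proof. \qed

\begin{proof}[Proof of Corollary~\ref{Cor_several}]
Conditioning on the absence of particles in $U_1\cup\dots\cup U_{i-1}$ amounts to setting the weight to zero there. The new weight is still admissible near $\overline{U_i}$. By Lemma~\ref{Lem_local} and Theorem~\ref{Thm_gen}, the logarithm of the conditional gap probability of $U_i$ is $\log\PP_n(U_i)+\OO(n^2e^{-\delta\sqrt n})$. Sum over $i$ and decrease $\delta$.
\end{proof}

\appendix

\section{Complete expansion for spherical caps}

Let $U=\{|z|<R\}$, $\varsigma=R^2/(1+R^2)$ and $\ell=R/(1+R^2)$. For the weight \eqref{sph} with $\alpha=c=0$, the result of Byun and Park \cite[Theorem 1.1]{BP24} reads
\begin{align}
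\begin{split}\label{BP}
\log\PP_n(U)&=\frac{\varsigma+\log(1-\varsigma)}2n^2-\frac\varsigma2n\log n+\varsigma\Big(1-\frac{\log(2\pi)}2-\log R\Big)n\\
&\quad+\ell\,\II_1\sqrt n+\Big(\frac13-\frac\varsigma2\Big)\log n+\Big(\frac23-\varsigma\Big)\log R\\
&\quad+(1-2\varsigma)\Big(\frac{\log(2\pi)}4-\frac23\II_2\Big)+1-\frac{11}{12}\varsigma-\zeta'(-1)+\OO(n^{-1/12}).
\end{split}
\end{align}
We extend this to real charges and to all orders. The proof does not use Sections~\ref{Sec_wall}--\ref{Sec_gen}.

\begin{prop}\label{Prop_cap}
Theorem~\ref{Thm_sph} holds for $U=\{|z|<R\}$.
\end{prop}

\begin{proof}
For this domain,
\begin{gather*}
\sigma(U)=\varsigma,\qquad \oint1=\ell,\qquad \oint\kappa=1-2\varsigma,\qquad p_0=R,\\
L=2\log R-2\varsigma,\qquad \mathcal E(1)=-\frac{\varsigma+\log(1-\varsigma)}2 .
\end{gather*}
Thus for $c=0$ the coefficients $A_1,\dots,A_6$ agree with \eqref{BP}. For general $c$, the first six terms of Theorem~\ref{Thm_sph} contain in addition
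\begin{equation}\label{cdep}
cN\log(1+R^2)+\frac{c-c^2}2\log(NR^2)+\log G(c+1).
\end{equation}
It is therefore enough to prove two claims. First, $\log\PP_n(U)\sim\sum_{j\ge-4}(a_j+a_j'\log N)h^j$, with coefficients depending only on $R$ and $c$, and with $a_j'=0$ for $j>0$. Second, passing from charge $0$ to charge $c$ changes this series by \eqref{cdep} plus $o(1)$.

The monomials are orthogonal both on $\C$ and on $\Omega$. Hence $\PP_n(U)=\prod_kI(k)$, where $k=j+c+\frac12$ with $0\le j<n$, and $I(k)=\|z^j\|_\Omega^2/\|z^j\|_\C^2$. Substitute $k=N\varsigma-\ell\eta/h$ and $|z|^2=R^2e^x$ with $x=2ht/\ell$. Then $I=\Xi_+/\Xi$, where $\Xi=\Xi_++\Xi_-$ and
$$
\Xi_\pm=\int_{\R_\pm}e^{-2\eta t}\,\mathsf w(t)\,dt,\qquad \mathsf w(t)=e^{(N\varsigma+\frac12)x}\Big(\frac{1+R^2}{1+R^2e^x}\Big)^{N+1}.
$$
By Taylor's formula and the concavity of $\log\mathsf w$, there are polynomials $\mathsf w_j$ such that
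\begin{equation}\label{wexp}
\mathsf w(t)=e^{-t^2}\Big(1+\sum_{1\le j<M}h^jt^j\mathsf w_j(t)\Big)+\OO(h^Me^{-|t|}),\qquad t\in\R .
\end{equation}
The beta integral gives $\log\Xi(k)=\mathcal G(k+\frac12)-\mathcal G(k-\frac12)$, where
$$
\mathcal G(k)=k\log\frac{(1+R^2)^N}{2h\,\Gamma(N+1)}-k^2\log R+\log\frac{G(k+1)}{G(N-k+1)} .
$$

Let $\chi(\eta)$ be smooth, equal to $0$ for $\eta\le1$ and to $1$ for $\eta\ge2$. Write $\log I=\Psi-\chi\log\Xi$. We claim that, uniformly in $k$,
\begin{equation}\label{Psi}
\Psi=\sum_{j<M}h^j\Psi_j(\eta)+\OO(h^{M-1}),\qquad \Psi_0+\chi\log(2\eta)\in\mathcal A^{-1},\qquad \Psi_j\in\mathcal A^{-j}\quad(j\ge1).
\end{equation}
For $\eta\ge2$ we have $\Psi=\log\Xi_+$, and \eqref{Psi} follows from \eqref{wexp} and Watson's lemma. For $-\log N\le\eta\le2$, Stirling's series expands $\pi^{-1/2}e^{-\eta^2}\Xi$ in powers of $h$, with leading term $1$, coefficients polynomial in $\eta$, and error $\OO(h^{M-1})$. Together with \eqref{wexp}, this expands $1-I=\Xi_-/\Xi$ with coefficients of Gaussian decay. For $\eta<-\log N$ both sides of \eqref{Psi} are $\OO(h^\infty)$, because $I$ increases with $k$. This proves \eqref{Psi}.

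The values of $\eta$ are $\eta_0-(j+\frac12)h/\ell$, where $\eta_0=h(N\varsigma-c)/\ell$. The Euler--Maclaurin formula gives, with absolute constants $\mathsf c_i$,
\begin{equation}\label{EM}
\sum_k\Psi_j\sim\frac\ell h\int_{-\infty}^{\eta_0}\Psi_j\,d\eta+\sum_{i\ge1}\mathsf c_i\Big(\frac h\ell\Big)^{2i-1}\Psi_j^{(2i-1)}(\eta_0).
\end{equation}
Logarithms of $N$ arise only from the integrals with $j\le1$. So $\sum_k\Psi$ has an expansion of the required form.

Write $\chi_k$ for the value of $\chi$ at the point $\eta$ corresponding to $k$. Summation by parts gives
$$
\sum_k\chi\log\Xi=\mathcal G(N\varsigma)-\mathcal G(c)+\sum_{k\in c+\mathbb Z}\big(\chi_{k-1/2}-\chi_{k+1/2}\big)\big(\mathcal G(k)-\mathcal G(N\varsigma)\big).
$$
The series of Stirling and Barnes \cite[Sections 5.11 and 5.17]{NIST} show that $\mathcal G(N\varsigma)-\mathcal G(c)$ has the required form. The last sum is supported in $0\le\eta\le3$. There the same series expand $\mathcal G(k)-\mathcal G(N\varsigma)$ in powers of $h$ with coefficients polynomial in $\eta$; the terms with $\log N$ cancel. By Poisson summation, the sum equals the corresponding integral up to $\OO(h^\infty)$. It thus has a complete expansion in $h$ that does not depend on $c$. This proves the first claim.

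Up to $o(1)$, the charge enters only through $\mathcal G(c)$ and through the upper limit of the integral in \eqref{EM} with $j=0$. The resulting change is
$$
c\log(2hNR)+\mathcal G(c)-\mathcal G(0)+o(1).
$$
Since $\log\frac{G(N+1)}{G(N-c+1)}=c\log\Gamma(N+1)-\frac{c+c^2}2\log N+o(1)$, this equals \eqref{cdep} plus $o(1)$.
\end{proof}

\end{document}
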